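\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Qb}{\overline{\mathbf Q}_p}
\newcommand{\Sn}{\mathbb S_n}
\newcommand{\HH}{\mathrm H}
\newcommand{\B}{\mathrm B}
\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}

\title{Survival of Hopkins' Exterior Classes via Galois Monodromy}
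\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We address the question of Hopkins and Hovey whether the cohomology of the Morava stabilizer group $\Sn$ with trivial coefficients survives to the homotopy of the $K(n)$-local sphere. For $n<p-1$ all of it does, because $\B\Sn$ is then $p$-adically equivalent to the unitary group $\U(n)$. This bound is sharp: for $p\ge 5$ and every height divisible by $p-1$, the generator in degree three supports a non-zero differential.
\end{abstract}

\maketitle

By a theorem of Lazard \cite{Laz}, the rational cohomology of the Morava stabilizer group $\Sn$ agrees with that of the unitary group $\U(n)$: it is exterior on classes of degrees $1,3,\dots,2n-1$. Write $W=W(\F_{p^n})$ for the ring of constants in $\pi_0$ of the Lubin-Tate spectrum $E_n$. Then $\HH^*(\Sn;W)$ maps to the second page of the $K(n)$-local Adams-Novikov spectral sequence, which we write with scalars extended to $W$:
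\begin{equation}\label{SS}
E_2^{s,t}=\HH^s(\Sn;\pi_t(E_n))\Rightarrow W\otimes_{\Z_p}\pi_{t-s}(L_{K(n)}S).
\end{equation}
One clause of Hopkins' chromatic splitting conjecture, as recorded in \cite[Conjecture 4.2]{Hov}, predicts that the exterior classes survive in \eqref{SS}. Hovey also poses their survival as a separate problem in \cite{HovList}.

The class of degree one survives by Devinatz-Hopkins \cite{DH}. By Barthel-Schlank-Stapleton-Weinstein \cite{BSSW}, some multiple of each exterior class survives to an element of infinite order, so the question is one about integral generators. For these, sparseness gives a positive answer when $n$ is at most about $\sqrt{2p}$. At height two and the primes $2$ and $3$, the spectral sequence has been analyzed through explicit resolutions \cite{BBGHPS}, \cite{GHM}. Other clauses of the conjecture are known to fail, at $n=p=2$ by \cite{Bea}, and at the heights $p\ge5$ and $p+1\ge 8$ by \cite{OAI}; see also \cite{BMR}. Those counterexamples concern the further localization $L_{n-1}L_{K(n)}S$. Our result concerns \eqref{SS} itself.

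\begin{theoremm}
Let $p$ be an odd prime.
\begin{enumerate}
\item If $n<p-1$, there is an equivalence of $p$-profinite spaces
$$\B\Sn\simeq \U(n),$$
and every non-zero class in $\HH^*(\Sn;W)$ survives to a non-zero class on the $E_\infty$-page of \eqref{SS}.
\item If $p\ge 5$ and $p-1$ divides $n$, then $\HH^3(\Sn;W)$ is free of rank one, and each of its generators supports a non-zero differential $d_{2p-1}$ in \eqref{SS}.
\end{enumerate}
\end{theoremm}

The answer to the survival problem is thus negative at every prime $p\ge5$, and the first height at which it fails is exactly $p-1$. We do not treat the prime $2$, and we do not decide the heights $n\ge p$ that are not divisible by $p-1$; see Remark \ref{rest}.

Both parts come from a single construction. The group $\Sn$ consists of $\Q_p$-points of a form of $\GL_n$. It therefore comes with a map $\B\Sn\to\B\U(n)$ which is invariant under the monodromy action of $\Gal(\Qb/\Q_p)$ on the \'etale homotopy type of the target. For $n<p-1$, suitable Galois elements have contractible homotopy fixed points. Two such elements give two null-homotopies, and hence a map to $\U(n)$, whose degree we find by a volume computation. At a general height the construction still produces cohomology classes. If $p-1$ divides $n$, these can be evaluated on a maximal torus.

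Much of the technique is borrowed. Approximating classifying spaces by Galois fixed points goes back to Quillen \cite{Qui} and Dwyer-Friedlander \cite{DF}, and our cohomology classes are continuous versions of those of Soul\'e \cite{Sou}. Detection on abelian subgroups of $\Sn$ is the method of Ravenel \cite{RavArf} and Henn \cite{Henn}. The volume computation rests on theorems of Huber-Kings \cite{HK} and Bloch-Kato \cite{BK}. That the mod $p$ cohomology of $\Sn$ is abstractly isomorphic to that of $\U(n)$ is due to Kang-Salch \cite{KS} for $p\gg n$, and to Dotto-Le Hung \cite{DL} for $n<p-1$; we use the latter result.

\section{Background on continuous Chern classes}

Throughout, $p$ is odd, and cohomology of profinite groups is continuous. We write $\doteq$ for equality up to a $p$-adic unit. Let $D$ be the central division algebra over $\Q_p$ of invariant $1/n$, so that $\Sn=\sO_D^\times$. For an algebraic extension $F$ of $\Q_p$, set $\Gamma_F=\Gal(\Qb/F)$, and abbreviate $\Gamma=\Gamma_{\Q_p}$.

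\subsection{Cohomology of $p$-adic Lie groups}\label{Lie}
For a compact open subgroup $G$ of the $\Q_p$-points of a connected linear algebraic group, Lazard \cite{Laz} gives a natural isomorphism $\HH^*(G;\Q_p)\simeq\HH^*(\mathrm{Lie}(G);\Q_p)$. We treat it as an identification. We also need the following facts.

\begin{enumerate}[label=(\alph*)]
\item\label{integral} For $G=1+p\sO_D$, it is induced by an isomorphism of $\HH^*(G;\Z_p)$ with the cohomology of the Lie lattice $p\sO_D$ \cite{HKN}.
\item\label{PD} If $p-1$ does not divide $n$, then $\Sn$ is an orientable Poincar\'e duality group at $p$ of dimension $n^2$ \cite{Laz}, \cite{SerreGC}. Thus $\HH^{n^2}(\Sn;\Z_p)\simeq\Z_p$, and a generator restricts on an open subgroup $G$ to $[\Sn:G]$ times a generator.
\item\label{dim} If $n<p-1$, then $\HH^*(\Sn;\F_p)$ has total dimension $2^n$ \cite{DL}.
\item\label{PR} If $p\ge5$, the group of elements of reduced norm one satisfies $\HH^i(\mathrm{SL}_1(D);\Q_p/\Z_p)=0$ for $i=1$ \cite{Rie} and for $i=2$ \cite{PR}.
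\end{enumerate}

Let $\rho_j\in\HH^{2j-1}(\mathfrak{gl}_N;\Q)$ be the suspension of the $j$-th de Rham Chern class. These classes are compatible as $N$ varies, and they span the primitives of $\HH^*(\mathfrak{gl}_\infty;\Q)$. The classes $(2\pi i)^{-j}\rho_j$ generate $\HH^*(\U(n);\Z)$. The volume of $\U(n)$ for the invariant form given by the matrix entries $z_{ab}$ is $\prod_{j=1}^n(2\pi)^j/(j-1)!$, see \cite{Mac}. Hence
\begin{equation}\label{volume}
\rho_1\cdots\rho_n=\pm\Big(\prod_{j=1}^n(j-1)!\Big)\bigwedge_{a,b}dz_{ab}\quad\text{in }\HH^{n^2}(\mathfrak{gl}_n;\Q).
\end{equation}
We also write $\rho_j\in\HH^{2j-1}(\Sn;\Q_p)$ for $1/n$ times the pullback of $\rho_j$ along the regular representation $\Sn\to\GL_{n^2}(\Z_p)$. By primitivity, it becomes the class of the same name under $D\otimes\Qb\simeq\mathfrak{gl}_n(\Qb)$.

\subsection{Chern classes of compact groups}\label{Chern}
For a profinite set $Z$ and an algebraic extension $F$ of $\Q_p$, let $C(Z,F)=C(Z,\Q_p)\otimes_{\Q_p}F$ be the ring of continuous functions, and $C^\infty(Z,F)$ its subring of locally constant ones. The next statement is a rigidity argument of the kind used by Suslin \cite{Sus}.

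\begin{lemma}\label{rigid}
The map $\Spec C(Z,F)\to\Spec C^\infty(Z,F)$ induces an isomorphism on \'etale cohomology with coefficients in any finite $\Gamma_F$-module.
\end{lemma}

\begin{proof}
Each cohomology group, regarded as a functor of the clopen subsets of $Z$, takes finite disjoint unions to products. It is therefore a sheaf on $Z$, and we may compare stalks. \'Etale cohomology commutes with filtered colimits of rings, so the stalks at $z$ are the cohomology of $F$ and that of the ring of germs of continuous functions at $z$. The latter ring is local with residue field $F$. It is henselian, because a simple root of a polynomial depends continuously on the coefficients. Hence it has the same cohomology as $F$.
\end{proof}

Let $\mathbf G$ be a linear algebraic group over $\Q_p$, and $G\subseteq\mathbf G(\Q_p)$ a compact subgroup. Regular functions are continuous, so there is a map of simplicial schemes
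\begin{equation}\label{bar}
\Spec C(G^\bullet,F)\to\B_\bullet\mathbf G_F
\end{equation}
between the bar constructions. By Lemma \ref{rigid}, the \'etale cohomology of its source is the cohomology of $G\times\Gamma_F$. A representation $V$ of $\mathbf G_F$ thus has Chern classes and Newton classes
$$c_j(V),\ s_j(V)\in\HH^{2j}(G\times\Gamma_F;\Z_p(j)),$$
where $s_j$ is the sum of the $j$-th powers of the Chern roots.

\begin{remark}\label{c1}
Suppose that $\mu_p\subseteq F$, and let $\theta$ be a character. By the Kummer sequence, $c_1(\theta)$ modulo $p$ classifies the central extension $\widetilde G\rtimes\Gamma_F$ of $G\times\Gamma_F$, where $\widetilde G=\{(g,w):w^p=\theta(g)\}$. Its component in $\HH^2(G;\mu_p)$ is thus the class of $\widetilde G$. Its component in $\Hom(G,\HH^1(\Gamma_F;\mu_p))=\Hom(G,F^\times/p)$ is, up to a universal sign, the reduction of $\theta$.
\end{remark}

\subsection{The regulator}
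For $j\ge2$, the cohomology $\HH^*(\Gamma;\Q_p(j))$ is concentrated in degree one, where the Bloch-Kato exponential $\exp:\Q_p\to\HH^1(\Gamma;\Q_p(j))$ is an isomorphism. Evaluating $c_j$ and $\rho_j$ on the Hurewicz image in the homology of the discrete group $\GL(\Z_p)$ defines maps
$$r_j:\mathrm K_{2j-1}(\Z_p)\to\HH^1(\Gamma;\Q_p(j)),\qquad b_j:\mathrm K_{2j-1}(\Z_p)\to\Q_p.$$
The first is Soul\'e's regulator.

\begin{theorem}[{\cite{HK}, \cite[Theorem 4.2]{BK}}]\label{HKBK}
Let $2\le j\le p-2$. Then $r_j\doteq\exp\circ\, b_j$, and $\HH^1(\Gamma;\Z_p(j))$ is freely generated by $\exp(p^j)$.
\end{theorem}

We need the first assertion as an identity between continuous cohomology classes. Fix a generator $(\zeta_{p^r})_r$ of $\Z_p(1)$. Put $\zeta=\zeta_p$, $K=\Q_p(\zeta)$ and $\Delta=\Gal(K/\Q_p)$, and let $\omega:\Gamma\to\Delta\simeq\F_p^\times$ be the cyclotomic character modulo $p$. Restriction to $K$ identifies $\HH^1(\Gamma;\F_p(j))$ with the $\omega^{1-j}$-eigenspace of $K^\times/p$.

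\begin{prop}\label{regulator}
For $2\le j\le p-2$, the standard representation of $\GL_N(\Z_p)$ has
$$s_j\doteq\rho_j\otimes\exp(1)\quad\text{in }\HH^{2j-1}(\GL_N(\Z_p);\Q_p)\otimes\HH^1(\Gamma;\Q_p(j)).$$
\end{prop}

\begin{proof}
For $a\ge1$ we have $\HH^0(\Gamma;\Q_p(a))=0$. A product of two Chern classes of positive degree therefore has Galois degree at least two, and vanishes rationally. Hence $s_j=\pm jc_j$, and the Whitney formula shows that $c_j$ is primitive. So $c_j=\rho_j\otimes\lambda$ for some $\lambda$ independent of $N$. Then $r_j=\lambda\, b_j$, and by Theorem \ref{HKBK} it suffices to prove that $r_j\ne0$.

Let $k=\Q(\mu_{p-1})\subseteq\Q_p$. Since $j<p$, the Chern class map
$$\mathrm K_{2j-1}(\sO_k)\otimes\Z_p\to\HH^1(\sO_k[1/p];\Z_p(j))$$
is surjective \cite{Sou}. As $\HH^1(\Gamma;\Z_p(j))$ is torsion-free, it is enough to find a class in the target with non-zero image in $\HH^1(\Gamma;\F_p(j))$.

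We use Soul\'e's twisted units. For $1\ne\xi\in\mu_{p-1}$, the units $1-\xi\zeta_{p^r}$ are compatible under norms. The corestrictions to $k$ of $[1-\xi\zeta_{p^r}]\otimes\zeta_{p^r}^{\otimes(j-1)}$ thus define a class in $\HH^1(\sO_k[1/p];\Z_p(j))$. Its image in $\HH^1(\Gamma;\F_p(j))$ is, up to sign, the $\omega^i$-component of $1-\xi\zeta\in K^\times/p$, where $i=p-j$ lies between $2$ and $p-2$.

The truncated logarithm $t=\log\zeta$ identifies $\sO_K/p$ with $\F_p[t]/(t^{p-1})$, and $\Delta$ acts on $t$ through $\omega$. So the $\omega^i$-component is non-zero as soon as the coefficient of $t^i$ in $\log\big((1-\xi e^t)/(1-\xi)\big)$ is. That coefficient is the value at $z=\xi$ of
$$\frac1{i!}\Big(z\frac d{dz}\Big)^i\log(1-z)=-\frac{z\,P(z)}{i!\,(1-z)^i},$$
where $P$ is a polynomial of degree $i-2$ with $P(0)=1$. There are $p-2>i-2$ choices of $\xi$, so one of them is not a root of $P$ modulo $p$.
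\end{proof}

\section{Galois monodromy and the Morava stabilizer group}

\subsection{The exterior classes}
Write $U^r_K=1+\m_K^r$, and similarly for other local fields. If $\pi$ is a uniformizer of $K$, then
$$K^\times=\pi^{\Z}\times\mu_{p-1}\times\mu_p\times U_K^2.$$
The logarithm identifies $U^2_K/p$ with $\m_K^2/\m_K^{p+1}$, in which every character of $\Delta$ occurs once. For each $j$ modulo $p-1$, choose $u_j\in U_K^2$ spanning the $\omega^{1-j}$-eigenspace. We take $u_1=1+p$.

The kernel of $K^\times/p\to K(\mu_{p^\infty})^\times/p$ is generated by $\zeta$, so the $u_j$ remain independent in the target. By Kummer theory we may thus fix an element $\gamma\in\Gamma$ which acts trivially on $\mu_{p^\infty}$ and satisfies
$$\gamma\big(u_j^{1/p}\big)=\zeta\,u_j^{1/p}\quad\text{for all }j.$$
From now on, $F$ denotes the fixed field of $\gamma$. Define $\kappa:F^\times\to\F_p$ by $\gamma(u^{1/p})=\zeta^{\kappa(u)}u^{1/p}$.

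The group $\Gamma_F$ is procyclic and torsion-free, with $p$-Sylow subgroup $\Z_p$. Hence $F$ has cohomological dimension one, and $\HH^*(\Gamma_F;\Z_p)=\Z_p\oplus\Z_p\varepsilon$ with $\varepsilon(\gamma)=1$. Our generator of $\Z_p(1)$ trivializes all Tate twists over $F$. The Brauer group of $F$ vanishes, so $D\otimes F$ has an $n$-dimensional module $V$. This is a representation over $F$ of the algebraic group $\mathbf G=\GL_1(D)$.

\begin{definition}
For $j\ge1$, let $x_j\in\HH^{2j-1}(\Sn;\Z_p)$ be the coefficient of $\varepsilon$ in
$$s_j(V)\in\HH^{2j}(\Sn;\Z_p)\oplus\HH^{2j-1}(\Sn;\Z_p)\,\varepsilon.$$
\end{definition}

\begin{lemma}\label{rational}
For $1\le j\le p-2$, we have $x_j\doteq p^{-j}\rho_j$ in $\HH^{2j-1}(\Sn;\Q_p)$.
\end{lemma}

\begin{proof}
Up to sign, the homomorphism $x_1$ sends $g$ to the value at $\gamma$ of the Kummer cocycle of the reduced norm $\mathrm{Nrd}(g)$. Since $\kappa(1+p)\ne0$, we get $x_1\doteq p^{-1}\log\mathrm{Nrd}\doteq p^{-1}\rho_1$.

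Now let $j\ge2$. Over $F$, the regular representation of $D$ becomes $V^{\oplus n}$. By Proposition \ref{regulator}, $x_j$ is therefore a unit multiple of $\rho_j$ times the value of $\exp(1)$ at $\gamma$. By Theorem \ref{HKBK}, the class $\exp(p^j)$ is integral and non-zero modulo $p$. As $\omega^{1-j}\ne1,\omega$, its reduction is a multiple of $u_j$. So its value at $\gamma$ is a unit.
\end{proof}

\subsection{The equivalence with the unitary group}
We work in the $\infty$-category of $p$-profinite spaces, and $p$-profinitely complete all spaces without further notice. In it, a map is an equivalence if and only if it is an isomorphism on $\F_p$-cohomology, and $\F_p$-cochains take fiber products to relative tensor products \cite{DAG}.

\begin{theorem}\label{unitary}
If $n<p-1$, there is an equivalence $f:\B\Sn\to\U(n)$, and $\HH^*(\Sn;\Z_p)$ is the exterior algebra on $x_1,\dots,x_n$.
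\end{theorem}

\begin{proof}
Let $X$ be the \'etale homotopy type of $\B_\bullet\mathbf G_{\Qb}$. It is equivalent to $\B\U(n)$ by \cite{Fri}, and $\Gamma$, regarded as a discrete group, acts on it. By Lemma \ref{rigid}, the \'etale homotopy type of $\Spec C(\Sn^s,\Qb)$ is the profinite set $\Sn^s$, on which $\Gamma$ acts trivially. So \eqref{bar}, taken over $\Qb$, gives a $\Gamma$-equivariant map $\B\Sn\to X$ with trivial action on the source.

Let $\tau\in\Gamma$ be such that $\omega(\tau)$ generates $\F_p^\times$. We claim that its homotopy fixed points
$$X^\tau=X\times_{X\times X}X$$
are contractible. Because $\mathbf G$ is an inner form of $\GL_n$, the class $c_j\in\HH^{2j}(X;\F_p(j))$ is Galois-invariant. Thus $\tau$ acts on the generator $c_j$ of $\HH^*(X;\F_p)=\F_p[c_1,\dots,c_n]$ by $\omega(\tau)^{\pm j}$, and this is different from $1$ as $j\le n<p-1$. The second page of the Eilenberg-Moore spectral sequence for $X^\tau$ is the Koszul homology of the elements $c_j-\tau^*c_j\doteq c_j$. That is just $\F_p$, which proves the claim.

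The claim applies to $\tau'=\gamma\tau$ as well. Let $\Phi$ be the free group on $\tau$ and $\tau'$. We define $f$ to be the composite
$$\B\Sn\to X^{h\Phi}\simeq X^\tau\times_XX^{\tau'}\simeq\Omega X\simeq\U(n).$$

By construction, $\B\Sn\to X$ factors $\Phi$-equivariantly through $\U(n)$ with its trivial action. Restrict the action to the infinite cyclic subgroup generated by $\gamma=\tau'\tau^{-1}$, and take equivariant cohomology. This factors the pullback along \eqref{bar} as
$$\HH^*(\B_\bullet\mathbf G_F;\Z_p)\to\HH^*(\U(n);\Z_p)\otimes\Lambda(\varepsilon)\xrightarrow{f^*}\HH^*(\Sn;\Z_p)\otimes\Lambda(\varepsilon).$$
Hence every $x_j$ lies in the image of $f^*$.

By the next Lemma \ref{top}, the product $x_1\cdots x_n$ is non-zero modulo $p$. Every non-zero ideal of a finite exterior algebra over a field contains the top class. So both of the maps
$$\HH^*(\U(n);\F_p)\xrightarrow{f^*}\HH^*(\Sn;\F_p)\leftarrow\Lambda_{\F_p}(x_1,\dots,x_n)$$
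are injective. They are bijective by fact \ref{dim} of Subsection \ref{Lie}, and both assertions follow.
\end{proof}

\begin{lemma}\label{top}
If $n<p-1$, then $x_1\cdots x_n$ generates $\HH^{n^2}(\Sn;\Z_p)$.
\end{lemma}

\begin{proof}
Let $\nu$ generate $\Lambda^{n^2}\Hom(\sO_D,\Z_p)$. By fact \ref{integral}, the top integral cohomology of $1+p\sO_D$ is generated by $p^{-n^2}\nu$. This subgroup has index $(p^n-1)p^{n(n-1)}$. So by fact \ref{PD}, the top integral cohomology of $\Sn$ is generated by $p^{-n}\nu$.

The order $\sO_D\otimes W\subseteq\mathrm M_n(W)$ consists of the matrices that are triangular modulo $p$, and has colength $n(n-1)/2$. The factorials in \eqref{volume} are units, so $\rho_1\cdots\rho_n\doteq p^{n(n-1)/2}\nu$. Lemma \ref{rational} now gives
\[x_1\cdots x_n\doteq p^{-n(n+1)/2}\,p^{n(n-1)/2}\,\nu=p^{-n}\nu.\qedhere\]
\end{proof}

\subsection{Restriction to a maximal torus}\label{torus section}
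Suppose now that $n=m(p-1)$. We first choose a suitable subfield of $D$.

\begin{lemma}\label{norm}
There is a totally ramified extension $L/K$ of degree $m$ such that $\mathrm N_{L/K}(U_L^2)\supseteq U_K^2$.
\end{lemma}

\begin{proof}
If $p$ does not divide $m$, any such extension will do, because the norm restricts on $U_K^2\subseteq U_L^2$ to the $m$-th power map.

If $p$ divides $m$, adjoin a root $\varpi$ of the Eisenstein polynomial $z^m-\pi z+\pi$. The different is generated by $m\varpi^{m-1}-\pi$, so it equals $\m_L^m$. Hence $\mathrm{Tr}(\m_L^{mr-1})=\m_K^r$. Let $r\ge2$ and $y\in\m_L^{mr-1}$. The higher elementary symmetric functions of the conjugates of $y$ have $K$-valuation at least $2r-2/m>r$, so
$$\mathrm N(1+y)\equiv1+\mathrm{Tr}(y)\pmod{\m_K^{r+1}}.$$
Thus the norm maps $U_L^{mr-1}$ onto $U_K^r/U_K^{r+1}$, and we conclude by completeness.
\end{proof}

The field $L$ has degree $n$ over $\Q_p$, so it embeds into $D$. Let $A=U_L^1\subseteq\Sn$. This is the product of $\Z_p^n$ and a non-trivial cyclic $p$-group, so
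\begin{equation}\label{HA}
\HH^*(A;\F_p)=\F_p[b]\otimes\Lambda\big(\Hom(A,\F_p)\big).
\end{equation}
Here $b\in\HH^2(A;\F_p)$ is the class of the abelian extension corresponding to the identity of $A[p]=\mu_p$ under $\mathrm{Ext}(A,\mu_p)\simeq\Hom(A[p],\mu_p)$.

\begin{prop}\label{torus}
For each $j\ge1$, there is a homomorphism $a_j:A\to\F_p$, non-zero on $U_L^2$, such that
$$x_j|_A=j\,b^{j-1}a_j\quad\text{in }\HH^{2j-1}(A;\F_p).$$
\end{prop}

\begin{proof}
Let $\mathbf T\subseteq\mathbf G$ be the torus whose $\Q_p$-points are $L^\times$. Over the finite \'etale $F$-algebra $R=L\otimes_{\Q_p}F$, it has a tautological character $\theta$. We claim that
$$s_j(V)=\tr_{R/F}\big(c_1(\theta)^j\big)\quad\text{in }\HH^{2j}(\B_\bullet\mathbf T_F;\F_p).$$
This holds over $\Qb$, where $V$ is the sum of the characters given by the embeddings of $L$. The cohomology of $\B_\bullet\mathbf T_{\Qb}$ is even, and $F$ has cohomological dimension one. So restriction to $\Qb$ is injective in even degrees, which proves the claim.

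Pull this identity back to $A$. We have $R=\prod_{\sigma\in\Delta}R_\sigma$ with $R_\sigma=L\otimes_{K,\sigma}F$. Over $R_\sigma$, the character $\theta$ restricts on $\mu_p$ to the $\omega(\sigma)$-th power map. By Remark \ref{c1}, we therefore have
$$c_1(\theta)=\omega(\sigma)b+e_\sigma,$$
where $e_\sigma\in\Hom(A,R_\sigma^\times/p)$ is the natural map, up to sign. Moreover $e_\sigma^2=0$, because $\HH^2(R_\sigma;\F_p)=0$. Hence
$$c_1(\theta)^j=\omega(\sigma)^jb^j+j\,\omega(\sigma)^{j-1}b^{j-1}e_\sigma.$$
The transfer $R_\sigma^\times/p\to F^\times/p$ is the norm. Taking the coefficient of $\varepsilon$ gives the desired formula, with
$$a_j(u)=\pm\sum_{\sigma\in\Delta}\omega(\sigma)^{j-1}\,\kappa\big(\sigma\,\mathrm N_{L/K}(u)\big).$$
By Lemma \ref{norm}, some $u\in U_L^2$ has norm $u_j$. For that $u$, each of the $p-1$ summands equals $1$, so $a_j(u)\ne0$.
\end{proof}

\section{Permanent cycles and differentials}

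It remains to transport the results of the previous Section into \eqref{SS}. We do so by comparing it with the Atiyah-Hirzebruch spectral sequence of $\B\Sn$.

\subsection{Comparison with stable cohomotopy}
Let $\mathcal E^\bullet$ be the $K(n)$-local Amitsur complex of $E_n$ over the spherical Witt vectors of $\F_{p^n}$. Its homotopy groups form the cosimplicial ring of continuous cochains
$$\pi_*(\mathcal E^\bullet)\simeq C(\Sn^\bullet,\pi_*(E_n)).$$
See \cite{DH}, or \cite{Gre} for a geometric proof that the Amitsur complex is a bar construction. The Bousfield-Kan spectral sequence of $\mathcal E^\bullet$ is \eqref{SS}. It is $W$-linear, and by Galois descent it is obtained from the $K(n)$-local Adams-Novikov spectral sequence by extending scalars.

Let $\mathcal C^s=\varinjlim_NS^{(\Sn/N)^s}$, where $N$ ranges over the open normal subgroups. An $\mathbb E_\infty$-map out of a finite product of copies of $S$ amounts to a decomposition of $1$ into orthogonal idempotents. The space of $\mathbb E_\infty$-maps $\mathcal C^s\to R$ is therefore the discrete set of ring maps $\pi_0(\mathcal C^s)\to\pi_0(R)$. So the inclusion of the locally constant integer-valued cochains lifts uniquely to a map of cosimplicial $\mathbb E_\infty$-rings
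\begin{equation}\label{compare}
\mathcal C^\bullet\to\mathcal E^\bullet.
\end{equation}

For a $p$-profinite space $Y=\{Y_\alpha\}$, let $S_p^Y=\varprojlim_i\varinjlim_\alpha M_i^{Y_\alpha}$, where $M_i=\tau_{\le i}(S/p^i)$. There is a natural Hurewicz map $\pi_{-s}(S_p^Y)\to\HH^s(Y;\Z_p)$.

\begin{lemma}\label{cohomotopy}
Every class in the image of $\pi_{-s}(S_p^{\B\Sn})\to\HH^s(\Sn;\Z_p)$ is a permanent cycle in \eqref{SS}.
\end{lemma}

\begin{proof}
Each $M_i$ is built from finitely many shifts of $\F_p$. So $M_i$-cochains are unaffected by $p$-profinite completion, and their totalization commutes with the colimit over $N$. Thus
$$S_p^{\B\Sn}\simeq\varprojlim_i\Tot(\mathcal C^\bullet\otimes M_i)\simeq\Tot\big((\mathcal C^\bullet)^\wedge_p\big).$$
The spectral sequence of the right-hand side has $E_2^{s,0}=\HH^s(\Sn;\Z_p)$, and it vanishes for $t<0$. Its edge map is the Hurewicz map, whose image therefore consists of permanent cycles. Since $\mathcal E^\bullet$ is $p$-complete, \eqref{compare} maps this spectral sequence to \eqref{SS}.
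\end{proof}

\begin{proof}[Proof of part (1) of the Theorem]
The equivalence is Theorem \ref{unitary}. Since $p\ge n$, the space $\U(n)$ is $p$-locally a product of spheres \cite{Serre}. Its Hurewicz map from stable cohomotopy is therefore surjective. By Lemma \ref{cohomotopy} and $W$-linearity, all of $\HH^*(\Sn;W)$ consists of permanent cycles.

This group is torsion-free by Theorem \ref{unitary}, and it injects into $E_2^{*,0}$ by \cite{BSSW}. The groups $E_2^{s,2k}$ for $k\ne0$ are torsion, because the central element $1+p$ acts on $\pi_{2k}(E_n)$ by $(1+p)^{\pm k}$. So only torsion classes of $E_2^{*,0}$ can become boundaries.
\end{proof}

\subsection{The first differential}
Assume that $n\ge2$, and put $q=2p-2$. Let $M=S/(p,v_1)$ be the Smith-Toda complex $V(1)$. Its only homotopy groups in degrees at most $q$ are $\pi_0(M)=\F_p$ and $\pi_{q-1}(M)=\F_p\alpha_1$. The $k$-invariant joining them is the Steenrod operation $P^1$, up to a unit.

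The spectral sequence of $\mathcal E^\bullet\otimes M$ has
\begin{equation}\label{SSM}
E_2^{s,*}=\HH^s(\Sn;\pi_*(E_n)/(p,v_1)),
\end{equation}
and it receives a map from \eqref{SS}. The action of the central subgroup $\mu_{p-1}$ forces both to vanish unless $q$ divides $t$. So in both of them $E_2=E_{2p-1}$. We write $\alpha_1\in\HH^1(\Sn;\pi_q(E_n))$ also for the class of the extension given by the $E_n$-homology of the cone $C\alpha_1$.

\begin{prop}\label{differential}
For every $x\in\HH^s(\Sn;\F_p)$, we have $d_{2p-1}(x)\doteq\alpha_1\cdot P^1(x)$ in \eqref{SSM}.
\end{prop}

\begin{proof}
For a cosimplicial spectrum $Y$, put $Y_a^b=\fib(\Tot_bY\to\Tot_{a-1}Y)$. Then
$$Y_r^{r+1}=\Sigma^{-r}\fib(N^rY\to N^{r+1}Y),$$
where $\pi_*(N^\bullet Y)$ is the normalized cochain complex of $\pi_*(Y)$. We apply this with $r=s+q$ to the map from $Y=\mathcal C^\bullet\otimes M$ to $Z=\mathcal E^\bullet\otimes M$. The spectral sequence of $Y$ is the colimit of the Atiyah-Hirzebruch spectral sequences for the $M$-cohomology of $\B(\Sn/N)$.

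Since $\pi_i(M)=0$ for $0<i<q-1$, the class $x$ lifts to some $\widetilde x\in\pi_{-s}(Y_s^{r-1})$. Consider its boundary $\partial\widetilde x\in\pi_{-s-1}(Y_r^{r+1})$. Since $\pi_1(M)=\pi_q(M)=0$, the groups $\pi_{-r}(Y_r^{r+1})$ and $\pi_{-s-1}(Y_r^{r+1})$ consist of the normalized $r$-cocycles with values in $\pi_0(M)$ and $\pi_{q-1}(M)$ respectively. Multiplication by $\alpha_1$ is an isomorphism between them. So
$$\partial\widetilde x=\alpha_1y$$
for a cocycle $y$. The first Atiyah-Hirzebruch differential is the $k$-invariant, so $[y]\doteq P^1(x)$.

Now pass to $Z$, whose terms have even homotopy. The group $\pi_{-s-1}(Z_r^{r+1})$ is the cokernel of $\pi_q(N^rZ)\to\pi_q(N^{r+1}Z)$. By the definition of the differentials, the image of $\partial\widetilde x$ in it is $d_{q+1}(x)$.

On the other hand, the cofiber sequence $M\to M\otimes C\alpha_1\to\Sigma^qM$ is short exact on homotopy groups after smashing with each $N^i\mathcal E$. The long exact sequence it induces on $(-)_r^{r+1}$ is therefore that of the snake lemma. Hence multiplication by $\alpha_1$ sends the cocycle $y$ to its image under the connecting homomorphism. That image is the cup product $\pm\alpha_1\cdot[y]$.
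\end{proof}

\subsection{Heights divisible by $p-1$}
The failure of survival is not confined to degree three.

\begin{theorem}\label{fail}
Let $p$ be odd and $n$ divisible by $p-1$. Then $d_{2p-1}(x_j)\ne0$ in \eqref{SS} for every $j\not\equiv0,1\pmod p$.
\end{theorem}

\begin{proof}
By Proposition \ref{differential}, it suffices to show that $\alpha_1\cdot P^1(x_j)\ne0$ in \eqref{SSM}. We restrict to the subgroup $A=U_L^1$ of Subsection \ref{torus section}, and reduce the coefficients modulo the maximal ideal of $\pi_0(E_n)$. They become $\F_{p^n}$ with trivial action.

Let $\Pi$ be the standard uniformizer of $D$. The class $\alpha_1$ is represented by $t_1\in BP_*BP$. Modulo the maximal ideal, it thus restricts to a homomorphism $1+\Pi\sO_D\to\F_{p^n}$ with kernel $1+\Pi^2\sO_D$, see \cite[Chapter 6]{Rav}. As $L$ is totally ramified of degree $n$ over $\Q_p$, its uniformizers are uniformizers of $D$. So $\alpha_1$ restricts on $A$ to a non-zero scalar multiple of a homomorphism $h:A\to\F_p$ with kernel $U_L^2$.

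We have $P^1(b)=b^p$ and $P^1(a_j)=0$. By Proposition \ref{torus}, the class $\alpha_1\cdot P^1(x_j)$ therefore restricts to a non-zero scalar multiple of
$$j(j-1)\,b^{j+p-2}\,h\,a_j.$$
The homomorphisms $h$ and $a_j$ are linearly independent, since $h$ is non-zero and vanishes on $U_L^2$, while $a_j$ does not vanish there. So this class is non-zero by \eqref{HA}.
\end{proof}

\begin{proof}[Proof of part (2) of the Theorem]
By Lazard's theorem, the finitely generated $\Z_p$-module $\HH^3(\Sn;\Z_p)$ has rank one. Its torsion is a quotient of $\HH^2(\Sn;\Q_p/\Z_p)$. That group vanishes by fact \ref{PR} and the Hochschild-Serre spectral sequence of
$$1\to\mathrm{SL}_1(D)\to\Sn\to\Z_p^\times\to1,$$
since $\Z_p^\times$ has $p$-cohomological dimension one. Hence $\HH^3(\Sn;W)\simeq W$. The class $x_2$ is non-zero modulo $p$ by Proposition \ref{torus}, so it is a generator. The claim follows from Theorem \ref{fail} and $W$-linearity.
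\end{proof}

\begin{remark}
At height $n=p-1$, Theorem \ref{fail} applies to each of $x_2,\dots,x_n$. So the degree one class of Devinatz-Hopkins is the only one among $x_1,\dots,x_n$ that survives, whereas one height lower they all do.
\end{remark}

\begin{remark}\label{rest}
The identity $P^1(s_j)=js_{j+p-1}$ gives $P^1(x_j)=jx_{j+p-1}$. Hence at every height $n\ge2$ we have
$$d_{2p-1}(x_2)\doteq\alpha_1\,x_{p+1}$$
in \eqref{SSM}. When $p-1$ does not divide $n$, the group $\Sn$ has no $p$-torsion, and its abelian subgroups cannot detect this product. We do not know for which such $n\ge p$ it is non-zero.
\end{remark}

\end{document}
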